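\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Roth's theorem in the field generated by an extremal number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\zeta$ be an extremal number in the sense of Roy, for instance a Fibonacci continued fraction. We prove that every irrational element of $\Q(\zeta)$ has irrationality exponent $2$. In particular this holds for the square and the cube of $\zeta$. We also obtain a Subspace Theorem for linear forms over $\Q(\zeta)$ with symmetric weights, in which $\zeta$ behaves like a quadratic irrational. Finally we confirm Roy's prediction that every extremal number has exponent of approximation by cubic algebraic integers equal to $(3+\sqrt5)/2$. The proofs rest on asymptotic expansions whose exponents lie in the ring of integers of $\Q(\sqrt5)$.
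\end{abstract}

\maketitle

{\footnotesize Math Subject Classification 2020: 11J82, 11J13, 11J87}

\section{Extremal numbers and their conjugates}

For a transcendental real number $\zeta$ and $n\geq1$, let $w_n(\zeta)$ be the supremum of all $w$ for which $0<|P(\zeta)|\leq H(P)^{-w}$ has infinitely many solutions $P\in\Z[T]$ of degree at most $n$. Here $H(P)$ is the largest absolute value of a coefficient. Thus $w_1(\zeta)+1$ is the irrationality exponent of $\zeta$. The height $H(\alpha)$ of an algebraic number is that of its minimal polynomial over $\Z$. We put
\[
\nu=\frac{1+\sqrt5}{2},\qquad \tau=\nu^2=\nu+1,\qquad \rho=\nu^3=2\nu+1 .
\]

A real number $\zeta$ that is neither rational nor quadratic is \emph{extremal} if, for some $c>0$, the system
\[
|x_0|\leq X,\qquad |x_0\zeta-x_1|\leq cX^{-1/\nu},\qquad |x_0\zeta^2-x_2|\leq cX^{-1/\nu}
\]
has a non-zero integer solution for every $X\geq 1$. Davenport and Schmidt~\cite{davsh} showed that no exponent larger than $1/\nu$ is possible. Roy~\cite{roy1} discovered that extremal numbers exist. They are transcendental, and they include the continued fractions $[0;a,b,a,a,b,\ldots]$ given by the Fibonacci word on two distinct positive integers. Apart from transcendence, we only use the following description, which combines \cite[Theorem~5.1]{roy1} and \cite[Proposition~3.1]{roy3}.

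\begin{theorem}[Roy]\label{roythm}
Let $\zeta$ be extremal. There are symmetric integer matrices
\[
\x_k=\begin{pmatrix}x_{k,0}&x_{k,1}\\ x_{k,1}&x_{k,2}\end{pmatrix},\qquad X_k:=\max_j|x_{k,j}|\to\infty,
\]
any three consecutive ones linearly independent, such that
\[
X_{k+1}\asymp X_k^{\nu},\qquad x_{k,j}=x_{k,0}\zeta^j+O(X_k^{-1}),\qquad 1\leq|\det\x_k|\ll1 .
\]
Moreover there is a non-singular integer matrix $M$ with $M^t\neq\pm M$ such that $\x_{k+2}$ is a rational multiple of $\x_{k+1}M_{k+1}\x_k$, where $M_k=M$ for even $k$ and $M_k=M^t$ for odd $k$.
\end{theorem}

Write $M=(m_{ij})_{0\leq i,j\leq1}$ and define
\[
\theta(T)=m_{00}+(m_{01}+m_{10})T+m_{11}T^2,\qquad
\phi(T)=-\frac{m_{00}+m_{10}T}{m_{01}+m_{11}T}.
\]
Transposing $M$ replaces the M\"obius map $\phi$ by its inverse. Since $M^t\neq\pm M$, we have $\theta\neq0$ and $\phi\neq\phi^{-1}$. Following~\cite{roy3} we call $\phi^{\pm1}(\zeta)$ the \emph{conjugates} of $\zeta$.

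For every extremal number, Roy~\cite{roy1} proved $w_1(\zeta)=1$ and $w_2(\zeta)=\rho$, and Schleischitz~\cite{schlei} proved $w_3(\zeta)=\rho$. Adamczewski and Bugeaud~\cite{adabu} showed that
\[
w_n(\zeta)\leq\exp\{c(\zeta)(\log 3n)^2(\log\log 3n)^2\}.
\]
If $f\in\Q(T)$ has degree $n\geq 1$, then $w_1(f(\zeta))\leq w_n(\zeta)$. So these results bound the irrationality exponents of $\zeta^2$ and $\zeta^3$ by $3+\sqrt5$, and those of higher powers by a quantity that grows with the power.

Extremal numbers arose from the problem of approximation by algebraic integers. By~\cite{davsh}, if $\zeta$ is neither rational nor quadratic, then
\begin{equation}\label{eq:ds}
|\zeta-\alpha|\ll H(\alpha)^{-\tau}
\end{equation}
for infinitely many algebraic integers $\alpha$ of degree at most three. Teuli\'e~\cite{teulie} obtained the same for units of degree four. In the introduction of~\cite{roy1}, Roy suggested that $\tau$ is the true exponent for cubic integers when $\zeta$ is extremal, and he proved $|\zeta-\alpha|\gg H(\alpha)^{-\tau-1}$. In~\cite{roy2} he showed that \eqref{eq:ds} is optimal for a special class of extremal numbers, all of which have $m_{11}=0$. This class contains no Fibonacci continued fraction. For Markoff extremal numbers with conjugates $\zeta\pm3$, Roy and Zelo~\cite{royzelo} proved $|R(\zeta)+P(\zeta)|\gg H(P)^{-\nu}$ for non-zero $P\in\Z[T]$ of degree at most two, where $R\in\Z[T]$ is fixed of degree $3$, $4$ or $5$. They left the case of quartic units open.

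\section{New results}

\subsection{Homogeneous approximation}

Our main result says that the conclusion of Roth's theorem holds throughout the transcendental field $\Q(\zeta)$.

\begin{theorem}\label{roth}
Let $\zeta$ be an extremal number and let $f\in\Q(T)$ be non-constant. Then $w_1(f(\zeta))=1$. In other words, for every $\epsilon>0$ only finitely many rational numbers $y/x$ satisfy
\[
\Big|f(\zeta)-\frac yx\Big|\leq |x|^{-2-\epsilon}.
\]
\end{theorem}

The method also applies to systems of linear forms. For a linear form $L$ with coefficients in $\Q(\zeta)$, let $L^{\phi}$ be the form obtained by replacing $\zeta$ with $\phi(\zeta)$.

\begin{theorem}\label{subspace}
Let $\zeta$ be an extremal number, and let $L_1,\ldots,L_n$ be linearly independent linear forms in $n$ variables over $\Q(\zeta)$. Let $\mu_1\leq\cdots\leq\mu_n$ be real numbers with $\mu_i+\mu_{n+1-i}=0$ for all $i$. Assume that
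\begin{equation}\label{eq:trans}
L_1,\ldots,L_j,\;L_1^{\phi},\ldots,L_{n-j}^{\phi}\quad\text{are linearly independent whenever }\mu_j<\mu_{j+1}.
\end{equation}
Then for every $\epsilon>0$ and all large $X$, no non-zero $\mathbf z\in\Z^n$ satisfies
\begin{equation}\label{eq:system}
|L_i(\mathbf z)|\leq X^{\mu_i-\epsilon},\qquad 1\leq i\leq n .
\end{equation}
\end{theorem}

By Minkowski's theorem the exponents $\mu_i$ are best possible. For a quadratic irrational, with the Galois conjugate in place of $\phi(\zeta)$, the corresponding statement is a form of Liouville's inequality. The symmetry of the weights cannot be dropped. Indeed, the forms $P(\zeta),P'(\zeta),P''(\zeta)$ on quadratic polynomials satisfy \eqref{eq:trans}, but $w_2(\zeta)>2$ shows that the conclusion fails for the weights $(-2,1,1)$. In particular our results do not determine $w_n(\zeta)$ for $n\geq4$.

As an example, take $n=2r$, weights $\mp1$, and $L_i(P)=P(\zeta^i)$ for $i\leq r$. Then \eqref{eq:trans} is the non-vanishing of a Vandermonde determinant. Hence all but finitely many $P\in\Z[T]$ of degree less than $2r$ satisfy
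\[
\max\{|P(\zeta)|,|P(\zeta^2)|,\ldots,|P(\zeta^r)|\}\geq H(P)^{-1-\epsilon}.
\]

\subsection{Approximation by algebraic integers}

\begin{theorem}\label{inhom}
Let $\zeta$ be an extremal number, let $\omega\in\Q(\zeta)$ lie outside $\Q+\Q\zeta+\Q\zeta^2$, and let $\epsilon>0$. Then all but finitely many $P\in\Z[T]$ of degree at most two satisfy
\[
|\omega+P(\zeta)|\geq H(P)^{-\nu-\epsilon}.
\]
\end{theorem}

The exponent $\nu$ is optimal for every $\omega$, by Bugeaud and Laurent~\cite{buglau}. In general $\epsilon$ cannot be traded for a constant factor, as the example $\omega=2\zeta^6$ in~\cite{royzelo} shows.

\begin{corollary}\label{cubic}
Let $\zeta$ be any extremal number and $\epsilon>0$. Then
\[
|\zeta-\alpha|\leq H(\alpha)^{-\tau-\epsilon}
\]
has only finitely many solutions $\alpha$ that are algebraic integers of degree at most three or units of degree four.
\end{corollary}

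Together with \eqref{eq:ds}, this confirms Roy's prediction. It also shows that Teuli\'e's exponent is optimal.

We outline the method. The entries of $\x_k$ have complete asymptotic expansions with exponents $\alpha\in\Z[\nu]$, and the Galois conjugates of these exponents are bounded. So only few exponents occur, and linear algebra produces integer sequences that approximate $f(\zeta)$ almost as well as Dirichlet's theorem allows. The terms whose exponents have the largest conjugates show that these approximations are not too good. Rings of sequences generated by the $x_{k,j}$, and dimension counts in them, were introduced by Roy and Villani~\cite{royvil}.

\section{Preparatory results}

We fix $\zeta$ and the data of Theorem~\ref{roythm}. All sequences are considered for large $k$ only.

\subsection{Asymptotic expansions}

Let $\Gamma=\Z[\nu]$, and let $\bar\alpha$ be the Galois conjugate of $\alpha\in\Gamma$. Thus $\bar\nu=-1/\nu$, and $|\alpha\bar\alpha|\geq1$ for $\alpha\neq0$. Suppose that complex numbers $Z_k$ satisfy
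\begin{equation}\label{eq:Z}
Z_{k+2}=Z_{k+1}Z_k,\qquad |Z_k|\asymp X_k .
\end{equation}
They will be specified in Lemma~\ref{expansion}. For $\alpha=r+s\nu\in\Gamma$ put $Z_k^\alpha=Z_k^rZ_{k+1}^s$. Then $|Z_k^\alpha|\asymp X_k^\alpha$ and $Z_{k+j}^\alpha=Z_k^{\nu^j\alpha}$.

Let $u=(u_k)$ be a sequence indexed by an infinite set of integers. We say that $u$ has the \emph{expansion} $\sum_{\alpha\in\Gamma}u[\alpha]Z^\alpha$ if, for every real $s$,
\[
u_k=\sum_{\alpha>-s}u[\alpha]Z_k^\alpha+O(X_k^{-s}),
\]
with only finitely many non-zero terms in the sum. The $\alpha$ with $u[\alpha]\neq0$ are the \emph{exponents} of $u$. The largest one is the \emph{order} $\ord u$, so that $|u_k|\asymp X_k^{\ord u}$. If there is none, the order is $-\infty$. The \emph{width} of $u$ is the supremum of $|\bar\alpha|$ over all exponents.

Expansions are unique. They can be added and multiplied, and one can divide by a non-zero expansion. The \emph{shift} of $u$ by $j$, that is $(u_{k+j})$, has its exponents multiplied by $\nu^j$. We call an expansion \emph{basic} if its exponents lie in $1+2\Gamma$ and both its order and its width are at most $1$.

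\begin{lemma}\label{leibniz}
Let $u_1,\ldots,u_s$ be basic expansions, and let $\Pi$ be the product of their shifts by $j_1,\ldots,j_s$. For an integer $p>\max j_i$ put
\[
\varepsilon_i=(-1)^{p-j_i},\qquad \alpha=\sum_i\varepsilon_i\nu^{j_i}-2\nu^p .
\]
Then
\[
\Pi[-\alpha]=0,\qquad \Pi[\alpha]=\sum_iu_i[\varepsilon_i-2\nu^{p-j_i}]\prod_{l\neq i}u_l[\varepsilon_l].
\]
\end{lemma}

\begin{proof}
Consider a term of the product with exponent $\pm\alpha$. Write the exponent taken from the $i$-th factor as $\pm\varepsilon_i\nu^{j_i}-2\delta_i$ with $\delta_i\in\Gamma$. Then $\sum\delta_i=\pm\nu^p$. The conjugate of $\varepsilon_i\nu^{j_i}$ is $(-1)^p\nu^{-j_i}$, and the $i$-th factor has width at most $\nu^{-j_i}$. So the non-zero $\bar\delta_i$ all have the same sign, and $\sum|\bar\delta_i|=\nu^{-p}$. Hence every non-zero $\delta_i$ has $|\delta_i|\geq\nu^p$.

On the other hand, the bound on the order gives $\delta_i\geq-\nu^{j_i}>-\nu^p$. So every non-zero $\delta_i$ is at least $\nu^p$. This excludes the lower sign. For the upper sign it forces one $\delta_i$ to equal $\nu^p$ and the others to vanish.
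\end{proof}

Choose complex multiples $W_1,W_2$ of $\x_1M_1,\x_2M_2$ with determinant $1$, and put $W_{k+2}=W_{k+1}W_k$. By Theorem~\ref{roythm} we have $W_k=\chi_k\x_kM_k$, where
\begin{equation}\label{eq:chi}
\chi_{k+2}\in\Q^{\ast}\chi_{k+1}\chi_k,\qquad \chi_k^{-2}=\det\x_k\det M\in\Z .
\end{equation}
In particular $\chi_k$ takes only finitely many values.

For $m\geq1$ let
\[
\F_m=\{Q/\theta^m:\ Q\in\Q[T],\ \deg Q\leq2m\},
\]
and let $\F_m(\zeta)$ be the space of values at $\zeta$. Both have dimension $2m+1$ over $\Q$. Moreover $1\in\F_m$ and $\F_m\F_d\subseteq\F_{m+d}$. For $g=(q_0+q_1T+q_2T^2)/\theta\in\F_1$ define
\[
\ell_k(g)=\chi_k(q_0x_{k,0}+q_1x_{k,1}+q_2x_{k,2}).
\]
Note that $\ell_k(1)=\tr W_k$.

\begin{lemma}\label{expansion}
There are numbers $Z_k$ satisfying \eqref{eq:Z} with the following properties. Let $k$ run through a fixed class modulo $2$. Put $\zeta_{1}=\zeta$, and put $\zeta_{-1}=\phi(\zeta)$ for odd $k$ and $\zeta_{-1}=\phi^{-1}(\zeta)$ for even $k$. Let $g\in\F_1$.
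\begin{enumerate}
\item[(i)] The sequence $\ell_k(g)$ has a basic expansion with coefficients in $\F_1(\zeta)$. For $g=1$ the coefficients are rational.
\item[(ii)] We have $\ell_k(g)=g(\zeta)Z_k+g(\zeta_{-1})Z_k^{-1}+O(X_k^{-\rho})$.
\item[(iii)] For $p\geq1$ and $\varepsilon=(-1)^p$, the coefficient at $\varepsilon-2\nu^p$ equals $c\,g'(\zeta_\varepsilon)+\tilde c\,g(\zeta_\varepsilon)$, where $c\neq0$ and $\tilde c$ do not depend on $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{An adapted basis.} Put
\[
N_k=\frac1{m_{01}-m_{10}}\begin{pmatrix}m_{01}&m_{11}\\-m_{00}&-m_{10}\end{pmatrix}
\]
for even $k$, and use the same formula with $M^t$ for odd $k$. Then $N_k+N_{k+1}=I$ and $\tr N_k=1$, and $\kappa=\det N_k$ is a non-zero rational constant. Moreover $M_kN_k$ is a multiple of $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

Let $\e=(1,\zeta)^t$ and $\e_k=N_k\e$. Then $\e_k+\e_{k+1}=\e$, and $\e_{k+1}$ is proportional to $(1,\zeta_{-1})^t$. The determinant of $B_k=(\e,\e_k)$ is a non-zero rational multiple of $\theta(\zeta)$. Write
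\[
A_k=B_k^{-1}W_kB_k=\begin{pmatrix}a_k&b_k\\c_k&d_k\end{pmatrix}.
\]
From $\x_k=x_{k,0}\e\e^t+O(X_k^{-1})$ and $\e^tJ\e=0$ we obtain
\[
W_k\e=\chi_kx_{k,0}\theta(\zeta)\e+O(X_k^{-1}),\qquad W_k\e_k=O(X_k^{-1}).
\]
Hence $|a_k|\asymp X_k$ and $b_k,c_k\ll X_k^{-1}$. Since $\det A_k=1$, also $|d_k|\asymp X_k^{-1}$. The matrix $W_kN_k$ is a multiple of $\x_kJ$ and so has trace zero. As $B_k^{-1}N_kB_k=\left(\begin{smallmatrix}0&-\kappa\\1&1\end{smallmatrix}\right)$, the conditions on the trace and the determinant read
\begin{equation}\label{eq:bd}
b_k=\kappa c_k-d_k,\qquad (a_k+c_k)d_k=1+\kappa c_k^2 .
\end{equation}
We have $B_{k+1}=B_kC$ with $C=\left(\begin{smallmatrix}1&1\\0&-1\end{smallmatrix}\right)=C^{-1}$. Therefore
\begin{equation}\label{eq:rec}
A_{k+2}=CA_{k+1}CA_k,\qquad
CA_kC=\begin{pmatrix}a_k+c_k&a_k+c_k-\kappa c_k\\-c_k&d_k-c_k\end{pmatrix}.
\end{equation}
The second column of this recurrence gives
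\begin{align}
\kappa(a_{k+1}+c_{k+1})c_k&=b_{k+2}+\kappa c_{k+1}d_k,\label{eq:c}\\
d_{k+2}&=d_{k+1}d_k-\kappa c_{k+1}c_k.\label{eq:d}
\end{align}

\emph{The first terms.} By \eqref{eq:c} we have $c_k\ll(X_{k+1}X_{k+2})^{-1}\asymp X_k^{-\rho}$. Since $(\rho-1)\tau=2\rho$, relation \eqref{eq:d} shows that
\[
\xi_k:=\log\frac{d_{k+2}}{d_{k+1}d_k}\ll X_k^{-2\rho}.
\]
With the Fibonacci numbers $F_1=F_2=1,F_3=2,\ldots$ put $v_k=\sum_{j\geq1}(-1)^jF_j\xi_{k+j-1}$. Then $v_k\ll X_k^{-2\rho}$ and $v_{k+2}-v_{k+1}-v_k=\xi_k$. So $Z_k=\exp(v_k)/d_k$ satisfies \eqref{eq:Z}. By \eqref{eq:bd},
\[
d_k=Z_k^{-1}(1+O(X_k^{-2\rho})),\qquad a_k+c_k=Z_k(1+O(X_k^{-2\rho})).
\]
The right hand side of \eqref{eq:c} is now $-Z_{k+2}^{-1}(1+O(X_k^{-2\tau}))$, and thus
\[
c_k=-\kappa^{-1}Z_k^{-\rho}(1+O(X_k^{-2\tau})).
\]
Since $2\rho-1>7$, we arrive at
\begin{equation}\label{eq:start}
A_k=\begin{pmatrix}1&0\\0&0\end{pmatrix}Z_k+\begin{pmatrix}0&-1\\0&1\end{pmatrix}Z_k^{-1}
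+\begin{pmatrix}1/\kappa&-1\\-1/\kappa&0\end{pmatrix}Z_k^{-\rho}+O(X_k^{-7}).
\end{equation}

\emph{The complete expansion.} Suppose that for some $s>\rho$ we have
\[
A_k=\sum E_\alpha Z_k^\alpha+O(X_k^{-s}),
\]
where the $E_\alpha$ are rational matrices and the sum runs over finitely many $\alpha\in1+2\Gamma$ with $\alpha\leq1$ and $|\bar\alpha|\leq1$. By \eqref{eq:start} this holds for $s=7$. Insert it into $A_k=CA_{k+1}^{-1}CA_{k+2}$, noting that $A_{k+1}^{-1}$ is the adjugate of $A_{k+1}$. The new exponents are $\nu\alpha_1+\tau\alpha_2$. They lie in $1+2\Gamma$, and their conjugates have absolute value at most $\nu^{-1}+\nu^{-2}=1$. Terms with exponent above $1$ cancel because $A_k\ll X_k$. The new error is $O(X_k^{-s'})$ with $s'=\nu s-\tau$, that is $s'-\rho=\nu(s-\rho)$. By iteration, the entries of $A_k$ have basic expansions with rational coefficients.

Now $\chi_k\x_k=B_kA_kB_k^{-1}M_k^{-1}$, where $B_k$ and $M_k$ depend only on the parity of $k$. So $\chi_k\x_k$ has a basic expansion with coefficients $Y_\alpha=B_kE_\alpha B_k^{-1}M_k^{-1}$, whose entries lie in $\F_1(\zeta)$. Together with $\ell_k(1)=\tr A_k$, this proves (i).

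By uniqueness the $Y_\alpha$ are symmetric. For $\varepsilon=\pm1$, formula \eqref{eq:start} shows that $Y_\varepsilon$ has rank one, that its image is spanned by $(1,\zeta_\varepsilon)^t$, and that $\tr(Y_\varepsilon M_k)=1$. Hence
\[
Y_\varepsilon=\frac1{\theta(\zeta_\varepsilon)}\begin{pmatrix}1&\zeta_\varepsilon\\ \zeta_\varepsilon&\zeta_\varepsilon^2\end{pmatrix},
\]
which gives (ii).

\emph{Proof of} (iii). Let $\alpha_p=(-1)^p-2\nu^p$, and let $\gamma_p$ be the coefficient of $(c_k)$ at $\alpha_p$. As $\alpha_1=\alpha_2=-\rho$, we have $\gamma_1=\gamma_2=-1/\kappa$. Solving \eqref{eq:rec} for $A_k$ gives
\[
c_k=c_{k+1}a_{k+2}+(a_{k+1}+c_{k+1})c_{k+2}.
\]
For $p\geq3$, Lemma~\ref{leibniz} and \eqref{eq:start} yield $\gamma_p=\gamma_{p-1}$ if $p$ is even and $\gamma_p=\gamma_{p-2}$ if $p$ is odd. So $\gamma_p\neq0$ for all $p$. Since $E_{\pm1}$ have lower left entry zero, $Y_{\alpha_p}$ is not a multiple of $Y_\varepsilon$.

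Let $y_0,y_1,y_2$ be the entries of $Y_{\alpha_p}$. The determinant of $\chi_k\x_k$ is constant, so its coefficient at $2\varepsilon-2\nu^p$ vanishes. By Lemma~\ref{leibniz} this means $y_2-2\zeta_\varepsilon y_1+\zeta_\varepsilon^2y_0=0$. Thus the functional $g\mapsto\sum q_jy_j$, extended to real coefficients, vanishes at $(T-\zeta_\varepsilon)^2/\theta$. It is therefore a combination of $g(\zeta_\varepsilon)$ and $g'(\zeta_\varepsilon)$, and we have just seen that it is not a multiple of $g(\zeta_\varepsilon)$.
\end{proof}

\subsection{Admissible sums}

From now on, expansions are taken along even $k$. The next lemma supplies sequences with a prescribed leading term.

\begin{lemma}\label{blocks}
Let $m\geq1$ and $i\in\{0,1\}$. Let $\beta\in i+2\Gamma$ be positive with $\beta|\bar\beta|\geq12m^2$. There is a $\Q$-linear map $g\mapsto\Theta_\beta(g)$ from $\F_m$ to sequences, with the following properties.
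\begin{enumerate}
\item[(i)] The numbers $\chi_k^{-i}\Theta_\beta(g)_k$ are rational with bounded denominators.
\item[(ii)] The sequence $\Theta_\beta(g)$ has an expansion of order at most $\beta$, with exponents in $i+2\Gamma$ and coefficients in $\F_m(\zeta)$.
\item[(iii)] Its coefficients at $\beta$ and $-\beta$ are $g(\zeta)$ and $g(\zeta^\ast)$, where $\zeta^\ast$ is a conjugate of $\zeta$ depending only on $\beta$. All other exponents $\alpha$ satisfy $|\bar\alpha|<|\bar\beta|$.
\item[(iv)] Let $p$ be an integer with $\nu^{2p-4}|\bar\beta|>\beta$. Put $\varepsilon=(-1)^p\operatorname{sgn}\bar\beta$ and $\alpha=\varepsilon\beta-2\nu^p$. Then
\[
\Theta_\beta(g)[-\alpha]=0,\qquad \Theta_\beta(g)[\alpha]=c\,g'(z)+\tilde c\,g(z),
\]
where $c\neq0$, $\tilde c$ and $z\in\{\zeta,\zeta^\ast\}$ do not depend on $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $j\in\Z$ with $(-1)^j=\operatorname{sgn}\bar\beta$ and $\nu^{-2j-4}\leq|\bar\beta|/\beta\leq\nu^{-2j}$. Then $(\beta,\bar\beta)$ lies in the cone spanned by $(\nu^j,\bar\nu^j)$ and $(\nu^{j+2},\bar\nu^{j+2})$. Since $\nu^j,\nu^{j+2}$ is a basis of $\Gamma$, there are integers $r,s\geq0$ with
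\[
\beta=r\nu^j+s\nu^{j+2},\qquad |\bar\beta|=r\nu^{-j}+s\nu^{-j-2}.
\]
From $12m^2\leq\beta|\bar\beta|\leq\tau(r+s)^2$ we get $\max\{r,s\}\geq m$.

Write each basis element $g=T^l/\theta^m$ of $\F_m$ as $g_1\cdots g_{r+s}$, where $m$ factors belong to $\{1/\theta,T/\theta,T^2/\theta\}$ and the others equal $1$. Place those $m$ factors among the first $r$ if $r\geq m$, and among the last $s$ otherwise. Put
\[
\Theta_\beta(g)_k=\prod_{t\leq r}\ell_{k+j}(g_t)\prod_{t>r}\ell_{k+j+2}(g_t),
\]
and extend by linearity.

This product is an integer times $\chi_{k+j}^r\chi_{k+j+2}^s$. By \eqref{eq:chi}, the homomorphism $\Gamma\to\mathbb C^\ast/\Q^\ast$ with $1\mapsto\chi_k$ and $\nu\mapsto\chi_{k+1}$ sends each $\nu^l$ to $\chi_{k+l}$ and is trivial on $2\Gamma$. So $\chi_k^{-i}\chi_{k+j}^r\chi_{k+j+2}^s$ is rational. It takes finitely many values, and (i) follows.

Claim (ii) is immediate from Lemma~\ref{expansion}(i). The widths of the factors add up to at most $|\bar\beta|$, and $\bar\nu^j$ and $\bar\nu^{j+2}$ have the same sign. So the value $|\bar\beta|$ is reached only if all factors contribute their first term in Lemma~\ref{expansion}(ii), or all contribute their second term. This proves (iii).

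The hypothesis of (iv) gives $p>j+2$, so Lemma~\ref{leibniz} applies with all signs equal to $\varepsilon$. All non-constant $g_t$ occur with the same shift, and hence with the same constant $c$ from Lemma~\ref{expansion}(iii). Now (iv) follows from the product rule for derivatives.
\end{proof}

An \emph{admissible sum of class} $i$ is a finite sum $U=\sum_\beta\Theta_\beta(g_\beta)$, with $\beta$ and $g_\beta$ as in Lemma~\ref{blocks}. Sums that are considered together use the same $m$. The $\beta$ with $g_\beta\neq0$ are the \emph{indices} of $U$. Distinct indices have distinct values of $|\bar\beta|$, and the one with the largest value is the \emph{extreme index}. If $\beta$ is the extreme index, then by Lemma~\ref{blocks}(iii) the width of $U$ is $|\bar\beta|$, and
\begin{equation}\label{eq:extreme}
U[\beta]=g_\beta(\zeta)\neq0,\qquad U[-\beta]=g_\beta(\zeta^\ast)\neq0 .
\end{equation}
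We use the same terms for vectors of admissible sums, where $g_\beta$ is a vector.

\begin{lemma}\label{siegel}
Let $U_1,\ldots,U_r$ be unknown admissible sums of prescribed classes, and put $\Lambda_i=\sum_ju_{ij}U_j$ for $1\leq i\leq s$. Assume that the $u_{ij}$ have expansions of width at most $1$, with coefficients in a finite-dimensional $\Q$-subspace of $\Q(\zeta)$. Assume also that the exponents of each $\Lambda_i$ lie in a fixed class modulo $2\Gamma$. Let $I_1,\ldots,I_r\subset(0,\infty)$ and $J_1,\ldots,J_s\subset\mathbb R$ be compact intervals of positive length with
\[
\sum|J_i|<\sum|I_j| .
\]
Then for any $B_0$ there are $U_1,\ldots,U_r$, not all zero, such that the indices $\beta$ of $U_j$ satisfy $\beta\in I_j$ and $|\bar\beta|\geq B_0$, and such that $\Lambda_i$ has no exponent in $J_i$.
\end{lemma}

\begin{proof}
For a fixed interval $I$, the number of $\alpha\in I$ in a given class modulo $2\Gamma$ with $|\bar\alpha|\leq B$ is asymptotic to $|I|B/(2\sqrt5)$ as $B\to\infty$. Indeed, multiplication by a suitable power of the unit $\rho\in1+2\Gamma$ turns this into a count of lattice points in a rectangle of the same area whose sides both tend to infinity.

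After multiplying by a non-zero element of $\Q(\zeta)$, we may assume that the coefficients of all $u_{ij}$ lie in some $\F_d(\zeta)$. Fix $m$ so large that
\[
(2m+2d+1)\sum|J_i|<(2m+1)\sum|I_j|.
\]
Allow all indices with $|\bar\beta|\leq B$. The lower bounds imposed on $|\bar\beta|$ exclude only finitely many of them. So the number of rational unknowns is asymptotic to $(2m+1)\sum|I_j|\,B/(2\sqrt5)$.

Each $\Lambda_i$ has width at most $B+1$ and coefficients in $\F_{m+d}(\zeta)$. So the number of homogeneous rational linear conditions is asymptotic to $(2m+2d+1)\sum|J_i|\,B/(2\sqrt5)$. For large $B$ there are more unknowns than conditions.
\end{proof}

The last lemma shows that, for a single number, Lemma~\ref{siegel} cannot be improved.

\begin{lemma}\label{zero}
Let $f\in\Q(T)$ be non-constant and $h\geq1$. Let $U,V$ be admissible sums of class $0$, not both zero, whose indices satisfy $\beta\leq h$ and $|\bar\beta|\geq50h$. Then
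\[
\ord(f(\zeta)U-V)\geq-h .
\]
\end{lemma}

\begin{proof}
Suppose that $D=f(\zeta)U-V$ has no exponent in $[-h,h]$. Let $\beta$ be the extreme index of $(U,V)$. From $D[\beta]=0$ and the transcendence of $\zeta$, the terms of index $\beta$ in $U$ and $V$ are $\Theta_\beta(g)$ and $\Theta_\beta(fg)$ for some $g\neq0$. Then $D[-\beta]=0$ gives $f(\zeta)=f(\zeta^\ast)$. Hence
\begin{equation}\label{eq:inv}
f\circ\phi=f\circ\phi^{-1}=f .
\end{equation}

We pass to the element of $2\Gamma\cap[-h,h]$ with the next largest conjugate. As in the three distance theorem, it differs from $\pm\beta$ by twice a unit. Put $\varepsilon_p=(-1)^p\operatorname{sgn}\bar\beta$, and let $p$ be the largest integer with
\[
\alpha:=\varepsilon_p\beta-2\nu^p\geq-h .
\]
Then $\alpha\in[-h,h]$. The failure of this inequality for $p+1$ and $p+2$ means that
\begin{equation}\label{eq:gap}
\varepsilon_p\beta-2\nu^{p+2}<-h,\qquad h<\varepsilon_p\beta+2\nu^{p+1}.
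\end{equation}
It follows that $\nu^{p+3}>h\geq1$, so $p\geq-2$. As $\nu^8<50$, Lemma~\ref{blocks}(iv) applies to $p$. Moreover $|\bar\alpha|=|\bar\beta|-2\nu^{-p}>0$.

We claim that no index $\beta_1$ satisfies $|\bar\alpha|<|\bar\beta_1|<|\bar\beta|$. Otherwise one of $\pm\beta_1$ equals $\varepsilon_p\beta-2\nu^p\delta$ with $\delta\in\Gamma$ and $0<\bar\delta<1$. By \eqref{eq:gap} we have $-\nu<\delta<\tau$. So the integer $(\delta-\bar\delta)/\sqrt5$ is $0$ or $\pm1$. The value $0$ contradicts $0<\bar\delta<1$, while the values $1$ and $-1$ force $\delta=\tau$ and $\delta=-\nu$. This proves the claim.

Thus only the indices $\beta$ and $|\alpha|$ can contribute to $D[\pm\alpha]$. By \eqref{eq:inv} and Lemma~\ref{blocks}(iii), the two contributions of the index $|\alpha|$ are the values of one rational function at $\zeta$ and at a conjugate of $\zeta$. So if one of them vanishes, both do. By Lemma~\ref{blocks}(iv), the index $\beta$ contributes nothing to $D[-\alpha]=0$. Hence both contributions of $|\alpha|$ vanish. Using Lemma~\ref{blocks}(iv) again, and $f(z)=f(\zeta)$, we find
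\[
D[\alpha]=f(\zeta)\Theta_\beta(g)[\alpha]-\Theta_\beta(fg)[\alpha]=-c\,f'(z)g(z).
\]
This is non-zero because $z$ is transcendental, a contradiction.
\end{proof}

\section{Proofs of Theorems~\ref{roth}, \ref{subspace} and \ref{inhom}}

Since $\tau<3$, every large real number lies in $[X_k,X_k^3]$ for some large even $k$. We write $\Vert\cdot\Vert$ for the distance to the nearest integer.

\begin{proof}[Proof of Theorem~\ref{roth}]
Fix $0<\eta<1/3$, and let $h$ belong to the finite set $\eta\Z\cap[1,4]$. Apply Lemma~\ref{siegel} to $f(\zeta)U-V$, with $U,V$ of class $0$ and
\[
I_1=I_2=[\eta/3,h],\qquad J_1=[-h+\eta,h],\qquad B_0=50h .
\]
By Lemma~\ref{zero}, the order of $f(\zeta)U-V$ lies in $[-h,-h+\eta)$. Clearing denominators, we obtain integers $U_k,V_k$ with
\[
|U_k|\ll X_k^h,\qquad X_k^{-h}\ll|f(\zeta)U_k-V_k|\ll X_k^{-h+\eta}
\]
for all large even $k$.

Let $x,y$ be integers with $x$ large and positive. Choose an even $k$ with $X_k\leq x\leq X_k^3$, and then $h$ with $X_k^{h-3\eta}\leq x\leq X_k^{h-2\eta}$. Then
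\[
X_k^{-3\eta}\ll x\,|f(\zeta)U_k-V_k|\ll X_k^{-\eta}.
\]
Therefore $|U_k|\,|xf(\zeta)-y|\geq\Vert xU_kf(\zeta)\Vert\gg X_k^{-3\eta}$, and so
\[
|xf(\zeta)-y|\gg X_k^{-h-3\eta}\geq x^{-1}X_k^{-6\eta}\geq x^{-1-6\eta}.
\]
The implied constants do not depend on $x$ and $y$, because only finitely many $h$ occur. Letting $\eta\to0$ gives $w_1(f(\zeta))\leq1$. The reverse inequality is Dirichlet's theorem.
\end{proof}

The next proof constructs a diagonally dominant matrix of approximations, as in Mahler's theory of perfect systems~\cite{mahler}.

\begin{proof}[Proof of Theorem~\ref{subspace}]
Fix a small $\eta>0$ and let $h\in\eta\Z\cap[1,4]$. We first show that no non-zero vector $\mathbf U$ of $n$ admissible sums of class $0$ satisfies
\begin{equation}\label{eq:toogood}
\ord L_i(\mathbf U)<h\mu_i,\qquad 1\leq i\leq n .
\end{equation}
Suppose otherwise. Let $\beta$ be the extreme index of $\mathbf U$, and let $\mathbf g\in\F_m^n$ be the corresponding non-zero vector. Let $j\geq1$ be the number of $i$ with $h\mu_i\leq\beta$. By the symmetry of the weights, $h\mu_i<-\beta$ for $i\leq n-j$. So \eqref{eq:extreme} gives
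\[
L_i(\mathbf g(\zeta))=0\quad(i\leq j),\qquad L_i(\mathbf g(\zeta^\ast))=0\quad(i\leq n-j).
\]
For $j=n$ this contradicts the independence of the $L_i$. For $j<n$ we have $\mu_j<\mu_{j+1}$ and $\mu_{n-j}<\mu_{n-j+1}$. If $\zeta^\ast=\phi^{-1}(\zeta)$, apply the automorphism $\zeta\mapsto\phi(\zeta)$ of $\Q(\zeta)$ to the second set of equations; this contradicts \eqref{eq:trans} for $j$. If $\zeta^\ast=\phi(\zeta)$, apply it to the first set; this contradicts \eqref{eq:trans} for $n-j$.

Now put $h^\ast=h\mu_n+2\eta$. For each $1\leq s\leq n$, apply Lemma~\ref{siegel} to the forms $L_i(\mathbf U)$ with
\[
I_1=\cdots=I_n=[\eta/(2n),h^\ast],\qquad J_s=[h\mu_s+\eta,h^\ast],\qquad J_i=[h\mu_i,h^\ast]\quad(i\neq s).
\]
The total lengths are $nh^\ast-\eta/2$ and $nh^\ast-\eta$. Since \eqref{eq:toogood} is impossible, the resulting vector $\mathbf U^{(s)}$ satisfies
\[
h\mu_s\leq\ord L_s(\mathbf U^{(s)})<h\mu_s+\eta,\qquad \ord L_i(\mathbf U^{(s)})<h\mu_i\quad(i\neq s).
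\]
In $\det(L_i(\mathbf U^{(s)}))$, the diagonal product has larger order than every other product. Hence $\mathbf U_k^{(1)},\ldots,\mathbf U_k^{(n)}$ are linearly independent for large even $k$. After clearing denominators they are integer vectors.

Given a large $X$, choose an even $k$ and $h$ as above with $X_k\leq X$ and $X_k^{h-\eta}\leq X\leq X_k^h$. Our $n$ vectors then satisfy $|L_i|\ll X^{\mu_i+(1+\mu_n)\eta}$ for all $i$. A non-zero solution of \eqref{eq:system}, together with a suitable choice of $n-1$ of them, would have a non-zero integer determinant of size
\[
\ll X^{-\epsilon+(n-1)(1+\mu_n)\eta}.
\]
This is impossible for small $\eta$ and large $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inhom}]
We will show that for every $\epsilon>0$ and all large $k$, of either parity,
\begin{equation}\label{eq:frac}
\Vert x_{k,0}\omega\Vert\geq X_k^{-\epsilon}.
\end{equation}
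The theorem then follows by Roy's argument from \cite[Section~9]{roy1}. Indeed, let $\epsilon$ be small and $H(P)$ large, and take the least $k$ with $X_k^{1-2\epsilon}\geq H(P)$. Then $\Vert x_{k,0}P(\zeta)\Vert\ll X_k^{-2\epsilon}$, and \eqref{eq:frac} gives
\[
|\omega+P(\zeta)|\gg X_k^{-1-\epsilon}\gg H(P)^{-\nu(1+\epsilon)/(1-2\epsilon)}.
\]

Suppose that \eqref{eq:frac} fails for all $k$ in an infinite set $S$. We may assume that these $k$ are even, since dropping $\x_1$ and transposing $M$ changes the parity. Let $y_k$ be the integer nearest to $x_{k,0}\omega$, and put
\[
u_k=\chi_kx_{k,0}\omega=\omega\,\ell_k(1/\theta).
\]

\emph{Step 1.} Let $0<\eta<\epsilon$. Apply Lemma~\ref{siegel} to $uU-V$, with $U$ of class $0$, $V$ of class $1$, and
\[
I_1=[\eta/3,\eta],\qquad I_2=[\eta/3,1+\eta],\qquad J_1=[0,1+\eta].
\]
We obtain $\ord(uU-V)<0$. Non-zero admissible sums have positive order, so neither $U$ nor $V$ vanishes. Let $\beta\leq\eta$ be the extreme index of $U$. The extreme index of $V$ is positive, so it must be an exponent of $uU$. Hence $V$ has width at most $|\bar\beta|+1$, and so has $uU-V$.

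For $k\in S$, the numbers
\[
U_ky_k-\chi_k^{-1}V_k=\chi_k^{-1}(u_kU_k-V_k)-U_k(x_{k,0}\omega-y_k)
\]
are rational with bounded denominators and tend to zero. So they vanish for large $k\in S$. Consequently $\Delta=u-V/U$ satisfies
\[
\Delta_k=\chi_k(x_{k,0}\omega-y_k)\qquad\text{for large }k\in S .
\]
The sequence $\Delta$ has an expansion along all even $k$, with exponents in $1+2\Gamma$. That expansion is determined by the values on $S$. So it has negative order, and it does not depend on $\eta$, $U$ or $V$.

\emph{Step 2.} We claim that $\Delta$ has width at most $1$. If not, let $\delta$ be its largest exponent with $|\bar\delta|>1$, and let $\Delta^\ast$ be $\Delta$ minus its terms with larger exponent. Since the expansion is independent of $\eta$, we can take $\eta$ so small that
\[
\Delta^\ast_k=\Delta[\delta]Z_k^\delta+O(X_k^{\delta-3\eta}).
\]
The removed terms have width at most $1$, and $U\Delta=uU-V$. So $U\Delta^\ast$ has width at most $|\bar\beta|+1$. On the other hand,
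\[
U_k\Delta_k^\ast=\Delta[\delta]Z_k^\delta U_k+O(X_k^{\delta-2\eta}).
\]
By \eqref{eq:extreme}, both $\delta+\beta$ and $\delta-\beta$ are exponents of $U\Delta^\ast$. Its width is therefore at least $|\bar\beta|+|\bar\delta|$, a contradiction.

The only $\delta\in1+2\Gamma$ with $-\rho<\delta<0$ and $|\bar\delta|\leq1$ is $-1$. Indeed, write $\delta=r+s\sqrt5$ with $r+s$ odd. The bounds on $\delta-\bar\delta$ give $s\in\{0,-1\}$, and $s=-1$ forces $\delta=-\rho$. By Lemma~\ref{expansion}(ii), the quotients $z_k=V_k/U_k=u_k-\Delta_k$ therefore satisfy
\begin{equation}\label{eq:zk}
z_k=\frac{\omega}{\theta(\zeta)}Z_k+c^\ast Z_k^{-1}+O(X_k^{-\rho})
\end{equation}
for all large even $k$, with a constant $c^\ast$.

\emph{Step 3.} Fix $\eta<\min\{\epsilon,1/20\}$. For even $k$ define
\[
z_{k+1}=\ell_{k-1}(1)z_k-z_{k-2}.
\]
Insert \eqref{eq:zk} and $\ell_{k-1}(1)=Z_{k-1}+Z_{k-1}^{-1}+O(X_{k+2}^{-1})$. The terms in $Z_{k-2}^{\pm1}$ cancel, and we get
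\[
z_{k+1}=\frac{\omega}{\theta(\zeta)}Z_{k+1}+O(X_{k+1}^{-1}).
\]
Hence $z_k=u_k+O(X_k^{-1})$ for all large $k$, even or odd. By \eqref{eq:chi} and Lemma~\ref{blocks}(i), the number $z_k/\chi_k$ is rational with denominator $\ll X_k^{2\eta}$. So the rational vectors
\[
\mathbf y_k=(x_{k,0},x_{k,1},x_{k,2},z_k/\chi_k)=x_{k,0}(1,\zeta,\zeta^2,\omega)+O(X_k^{-1})
\]
satisfy
\[
|\det(\mathbf y_k,\ldots,\mathbf y_{k+3})|\ll\frac{X_{k+3}}{X_kX_{k+1}X_{k+2}}\asymp X_k^{-1}.
\]
As $1+\nu+\tau+\rho<10$, this determinant has denominator $\ll X_k^{20\eta}$. It thus vanishes for large $k$. Any three consecutive $\mathbf y_k$ are linearly independent by Theorem~\ref{roythm}. So all $\mathbf y_k$ with large $k$ lie in one rational hyperplane, which must contain $(1,\zeta,\zeta^2,\omega)$. This contradicts the hypothesis on $\omega$ and proves \eqref{eq:frac}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cubic}]
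Let $Q$ be the minimal polynomial of $\alpha$, and assume $|\zeta-\alpha|\leq1$. Then $|Q(\zeta)|\ll H(\alpha)|\zeta-\alpha|$. If $\alpha$ is an algebraic integer of degree $d\leq3$, then
\[
\zeta^{3-d}Q(\zeta)=\zeta^3+P(\zeta).
\]
If $\alpha$ is a unit of degree four, then
\[
\zeta^{-1}Q(\zeta)=\zeta^3\pm\zeta^{-1}+P(\zeta).
\]
In both cases $P\in\Z[T]$ has degree at most two, and $H(P)=H(\alpha)$ as soon as $H(\alpha)>1$. The claim follows from Theorem~\ref{inhom}, because $\tau=\nu+1$.
\end{proof}

\end{document}
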